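\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\mo}{\triangleleft}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\uhr}{\upharpoonright}
\newcommand{\fr}{{}^\frown}
\newcommand{\po}{\mathcal{P}}
\newcommand{\qo}{\mathcal{Q}}
\newcommand{\co}{\mathcal{C}}
\newcommand{\bo}{\mathcal{B}}
\newcommand{\A}{\mathfrak{A}}
\newcommand{\Salg}{\mathfrak{S}}
\DeclareMathOperator{\Cof}{Cof}
\DeclareMathOperator{\cf}{cf}
\DeclareMathOperator{\dom}{dom}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\GCH}{GCH}

\title{The structure of the Mitchell order without the GCH}
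\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine the possible structures of the Mitchell order on the normal measures on $\kappa$, for all values of $2^\kappa$ and $2^{2^\kappa}$. Over an extender model in which $\kappa$ is strong, an order can be realized together with prescribed values of these two cardinals if and only if it is well-founded, has size at most $2^{2^\kappa}$, and has no element with more than $2^\kappa$ predecessors. In particular, well-founded orders of all sizes can be realized at one and the same cardinal.
\end{abstract}

\section{Introduction}

Which orders can appear as the Mitchell order at a measurable cardinal? For normal measures $U,W$ on $\kappa$, the relation $U\mo W$ holds if $U$ is a member of the ultrapower of $V$ by $W$. We write $\mo(\kappa)$ for the resulting partial order. Three restrictions on $\mo(\kappa)$ are provable in ZFC. It is well-founded, by a theorem of Mitchell \cite{M}. It has at most $2^{2^\kappa}$ elements. Finally, no element has more than $2^\kappa$ predecessors, since each predecessor is represented by a function from $\kappa$ to $V_\kappa$. We show that there is no fourth restriction, whatever the values of $2^\kappa$ and $2^{2^\kappa}$ may be.

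The oldest form of the problem concerns the number of normal measures. Kunen \cite{K} showed that there can be just one, and Kunen and Paris \cite{KP} that there can be $2^{2^\kappa}$. Friedman and Magidor \cite{FM} obtained every number up to $\kappa^{++}$ from a single measurable cardinal. Kaplan \cite{Kap} gave a proof of their theorem without fine structure, which was applied to much larger cardinals in \cite{AKP}. Far less is known when the $\GCH$ fails at $\kappa$. Friedman and Magidor built a model with a unique normal measure and $2^\kappa=\kappa^{++}$, and Ben-Neria and Kaplan \cite{BK} built one which also satisfies the Ultrapower Axiom.

As for the order itself, Mitchell \cite{M} realized well-orders and Baldwin \cite{Ba} pre-well-orders. Cummings \cite{C1,C2} and Witzany \cite{W} found extensions in which large families of orders embed into $\mo(\kappa)$. The closest work to ours is that of Ben-Neria, who realized the tame orders of size at most $\kappa$ in \cite{B1}, and all well-founded orders of size at most $\kappa$ in \cite{B2}. There the cardinal $\kappa$ has to be chosen at least as large as the order. We know of no published construction which determines $\mo(\kappa)$ while $2^\kappa>\kappa^{++}$.

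Suppose that we force $2^\kappa=\lambda$ with an iteration. The $\kappa$-th stage of the iteration in a normal ultrapower then has to supply $\lambda$ subsets of $\kappa$. These may be permuted or altered, and each change gives a new measure. Moreover, the restriction of the ultrapower to the ground model need not contain $H(\lambda)$, so a coding at $\lambda$ says little about it. What all normal ultrapowers share is $H(\kappa^+)$.

Our idea is therefore to code a structure of arbitrary size at $\kappa^+$. We add a sequence $d$ of length $\kappa^+$ which every normal ultrapower is forced to reproduce. The sequence behaves like a diamond sequence, except that it fails to guess precisely the edges of a prescribed structure. Consequently, the $\kappa$-th stage of any normal ultrapower is a substructure of this structure. We design the structure so that the substructures which can occur correspond to the elements of a given order. This leads to our main result.

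\begin{theorem}\label{main}
Let $V=L[E]$ be an iterable extender model in which $\kappa$ is strong. Let $\lambda,\mu$ be cardinals with $\cf(\lambda)>\kappa$ and $\cf(\mu)>\lambda$. For a nonempty partial order $(S,<_S)$, the following are equivalent.
\begin{enumerate}
\item There is a cofinality preserving generic extension in which $2^\kappa=\lambda$, $2^\lambda=\mu$, and $\mo(\kappa)\cong(S,<_S)$.
\item $(S,<_S)$ is well-founded, $|S|\leq\mu$, and every element of $S$ has at most $\lambda$ predecessors.
\end{enumerate}
\end{theorem}

\noindent The conditions on $\lambda$ and $\mu$ are just those of K\"onig's theorem. It follows that every nonempty well-founded order, however large, can be realized at the fixed cardinal $\kappa$. It also follows that the number of normal measures on $\kappa$ can be any nonzero cardinal, independently of the value of $2^\kappa$. Question 1 of \cite{B2}, about orders of size $\kappa^+$, is a special case.

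Several ingredients are borrowed. Nonstationary supports, and the use of canonical stationary sets to make a generic unique, come from \cite{FM}. The plan of turning a family of extenders into the normal measures of an extension is that of \cite{B2}. Our poset for adding subsets of $\kappa$ is a Grigorieff-style variant of the Sacks products of Friedman and Thompson \cite{FT}, and is lifted by their method. The promises which govern $d$ resemble those of almost disjoint coding and of L\"ucke's generic tree coding \cite{L}. We use Hamkins' gap forcing theorem as in \cite{ACH} and \cite{Kap}.

In Section \ref{sec2} we introduce the poset used at a single stage, and determine which objects the sequence $d$ fails to guess. In Section \ref{sec3} we iterate this poset, classify the normal measures of the extension, and prove Theorem \ref{main}. Section \ref{sec4} lists some questions. We follow the Jerusalem convention, so $q\geq p$ means that $q$ is stronger than $p$.

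\section{Certifying a Structure}\label{sec2}

Throughout this section $\nu$ is an inaccessible cardinal with $2^\nu=\nu^+$, and $\lambda>\nu$ is a cardinal. We are also given pairwise disjoint stationary sets $T_w\subseteq\nu^+\cap\Cof(\nu)$, indexed by $w\in H(\nu^+)$.

\subsection{The Posets $\co$, $\bo$ and $\qo$}

\begin{definition}[$Z$, $\co$]
Let $Z=\nu\cap\Cof(\omega)$. A condition in $\co$ is a partial function $p:\lambda\times Z\to2$ of size at most $\nu$, such that $\{\alpha\mid(\xi,\alpha)\in\dom(p)\}$ is nonstationary in $\nu$ for every $\xi<\lambda$. The order is inclusion.
\end{definition}

The poset $\co$ is $<\nu$-closed. It adds a function $g:\lambda\times Z\to2$, whose columns we denote by $g_\xi$. It factors as a product along every partition of $\lambda$ into two sets. Hence $g_\xi\notin V[g\uhr(B\times Z)]$ whenever $B\in V$ and $\xi\notin B$.

\begin{definition}[$\lambda$-algebras, diagrams]
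A \emph{$\lambda$-algebra} is a triple $\A=(A,e,x)$ with $e:A\times\lambda\to A$ and $x:A\times\lambda\to2$. An \emph{embedding} of $(A',e',x')$ into $\A$ is an injection $\iota:A'\to A$ such that $\iota(e'(r,\xi))=e(\iota(r),\xi)$ and $x'(r,\xi)=x(\iota(r),\xi)$.

Let $\mu$ be a cardinal, possibly $0$. The \emph{diagram} of $(\A,\mu)$ has a set of \emph{vertices} $I$, which is the disjoint union of $\lambda$ (the \emph{columns}), $\lambda\times Z\times2$ (the \emph{switches}), $A$ (the \emph{points}), and $\mu$ (the \emph{idle} vertices). Its \emph{edges} are the following tuples, each consisting of a label below $\nu$ followed by vertices:
\begin{itemize}
\item[(E1)] $\la2,\xi,\xi'\ra$, for columns $\xi<\xi'$;
\item[(E2)] $\la\alpha+\epsilon,\xi,(\xi,\alpha,\epsilon)\ra$, for every switch $(\xi,\alpha,\epsilon)$;
\item[(E3)] $\la x(r,\xi),r,\xi,e(r,\xi)\ra$, for every point $r$ and column $\xi$.
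\end{itemize}
\end{definition}

The label of an edge determines its type, and an edge contains at most one switch. A \emph{pattern} is a tuple $y=\la l,y_1,\dots,y_n\ra$, where $l<\nu$, $n\in\{2,3\}$, and the $y_m$ are functions from a common ordinal into $\nu^+$. We write $y|\alpha$ for $\la l,y_1\uhr\alpha,\dots,y_n\uhr\alpha\ra$. If $\rho$ is an edge and $\vec b$ assigns such a function $b_u$ to each vertex $u$ of $\rho$, then $\rho[\vec b]$ is the pattern obtained by substituting $b_u$ for $u$. Note that $0$ and $1$ are not patterns.

\begin{definition}[$\bo$]
A condition in $\bo$ is a pair $k=(d^k,\vec b^k)$ such that, for some $\eta^k<\nu^+$ (the \emph{height} of $k$) and some $J^k\subseteq I$ of size at most $\nu$:
\begin{enumerate}
\item $d^k:\eta^k+1\to H(\nu^+)$, $d^k(0)=0$, and $c(d^k)=\{\alpha\mid d^k(\alpha)\neq0\}$ is closed;
\item if $c(d^k)\cap T_w\neq\emptyset$ then $w\subseteq d^k$;
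\item $\vec b^k=\la b^k_u\mid u\in J^k\ra$, where each \emph{branch} $b_u^k$ is a function from $\eta^k+1$ to $\nu^+$.
\end{enumerate}
We set $k'\geq k$ if $d^{k'}\supseteq d^k$, $J^{k'}\supseteq J^k$, $b_u^{k'}\supseteq b^k_u$ for all $u\in J^k$, and $k'$ keeps the following \emph{promise} about every edge $\rho$ with vertices in $J^k$:
\[ d^{k'}(\alpha)\neq\rho[\vec b^{k'}]|\alpha\quad\text{for every limit ordinal }\alpha\in(\eta^k,\eta^{k'}].\]
For $J\subseteq I$, the condition $k\uhr J$ is obtained by discarding the vertices outside $J$.
\end{definition}

\begin{lemma}\label{B}${}$
\begin{enumerate}
\item $\bo$ is $<\nu$-closed.
\item Given $k$, $\beta<\nu^+$, and a set $J$ of at most $\nu$ vertices, there is $k'\geq k$ with $J\subseteq J^{k'}$ and $\beta<\eta^{k'}\in c(d^{k'})$, whose branches are pairwise distinct.
\item If $J^{k'}\subseteq J$ and $k'\geq k\uhr J$, then there is $k''\geq k$ with $k''\uhr J=k'$.
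\end{enumerate}
\end{lemma}
\begin{proof}
(1) Take the union of the given sequence. If the heights have no maximum, their supremum $\eta$ has cofinality below $\nu$ and so lies in no $T_w$. In this case put $d(\eta)=1$ and $b_u(\eta)=0$.

(2) Give the new vertices arbitrary branches. Continue $d^k$ by zeros up to a large successor ordinal $\eta$, put $d(\eta)=1$, and extend the branches so that they take distinct values at $\eta$.

(3) Choose $\beta<\nu^+$ outside the transitive closure of $d^{k'}$. Add to $k'$ the vertices $u\in J^k\setminus J$, continuing each $b_u^k$ with the constant value $\beta$. If an edge contains such a vertex, then $\beta$ occurs in its pattern below every limit $\alpha>\eta^k$. So the promise about this edge is kept.
\end{proof}

We want the generic to record the values of $g$. For this purpose, the branch of the switch $(\xi,\alpha,\epsilon)$ will be retained only if $g(\xi,\alpha)=\epsilon$.

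\begin{definition}[$I_p$, $\qo(\A,\mu)$]
A condition $p\in\co$ \emph{rejects} the switch $(\xi,\alpha,\epsilon)$ if $p(\xi,\alpha)=1-\epsilon$. Let $I_p$ be the set of vertices not rejected by $p$. The poset $\qo=\qo(\A,\mu)$ is the set $\co\times\bo$, with
\[(p',k')\geq(p,k)\iff p'\supseteq p\ \text{ and }\ k'\uhr I_{p'}\geq k\uhr I_{p'}.\]
We denote the product order on $\co\times\bo$ by $\geq^*$, and write $\qo(\A)$ for $\qo(\A,0)$.
\end{definition}

\begin{lemma}\label{Q}${}$
\begin{enumerate}
\item $\qo$ is $<\nu$-closed in both orders, and satisfies the $\nu^{++}$-c.c.
\item Every dense open subset of $\qo$ is dense and open with respect to $\geq^*$.
\item If $\iota$ embeds $\A'$ into $\A$, then pulling conditions back along $\iota$ is a projection of $\qo(\A,\mu)$ to $\qo(\A')$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) Let $\la(p_i,k_i)\ra$ be a $\geq$-increasing sequence of length below $\nu$, and let $p=\bigcup p_i$. The conditions $k_i\uhr I_p$ increase in $\bo$, and Lemma \ref{B}(1) gives a bound. Closure under $\geq^*$ is clear. By the $\Delta$-system lemma, among any $\nu^{++}$ conditions there are two which have the same $d^k$ and agree on their common columns and vertices. Their union extends both.

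(2) Suppose that $(p',k')\geq(p,k)$. Lemma \ref{B}(3) gives $k''\geq k$ with $k''\uhr I_{p'}=k'\uhr I_{p'}$. Then $(p',k'')\geq^*(p,k)$, and $(p',k'')$ is equivalent to $(p',k')$. This gives density. Openness holds because $\geq^*$ is contained in $\geq$.

(3) Extended by the identity on columns and switches, $\iota$ identifies the diagram of $\A'$ with an induced subdiagram. As in (2), it suffices to lift $\geq^*$-extensions, and this is Lemma \ref{B}(3).
\end{proof}

Let $h\subseteq\qo$ be generic. The first coordinates of its members form a $\co$-generic filter, with union $g$. A vertex is \emph{active} unless it is a switch $(\xi,\alpha,\epsilon)$ with $g(\xi,\alpha)\neq\epsilon$. An edge is active if all its vertices are. Let $d=\bigcup\{d^k\mid(p,k)\in h\}$, and for active $u$ let $b_u$ be the union of the branches $b_u^k$ occurring in $h$.

By Lemma \ref{B}(2), these functions have domain $\nu^+$, the $b_u$ are pairwise distinct, and $c(d)$ is closed and unbounded. Moreover, $w\subseteq d$ whenever $c(d)$ meets $T_w$. A switch which is not rejected by $p$ can be made active by adding at most one bit to $p$. This gives the following observation.
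\begin{itemize}
\item[$(*)$] If $\Delta\in V$ is a set of inactive switches, then some condition $p\subseteq g$ rejects all members of $\Delta$.
\end{itemize}

\begin{lemma}\label{determined}
A condition $(p,k)$ belongs to $h$ if and only if $p\subseteq g$, $d^k\subseteq d$, $b_u^k\subseteq b_u$ for every active $u\in J^k$, and $d(\alpha)\neq\rho[\vec b]|\alpha$ for every active edge $\rho$ in $J^k$ and every limit $\alpha>\eta^k$.
\end{lemma}
\begin{proof}
Members of $h$ clearly have these properties. Suppose that $(p,k)$ has them, and choose $(p',k')\in h$ with $p'\supseteq p$, $\eta^{k'}\geq\eta^k$ and $J^{k'}\supseteq J^k$. Each $u\in J^k$ with $b_u^k\not\subseteq b_u^{k'}$ is an inactive switch. Each edge about which $k'$ breaks a promise of $k$ contains an inactive switch. By $(*)$ there is $(p'',k'')\geq(p',k')$ in $h$ such that $p''$ rejects all these switches. Then $(p'',k'')\geq(p,k)$.
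\end{proof}

\subsection{Fusion}

By a \emph{$\nu$-model} we mean an elementary submodel $N$ of a large $H(\theta)$ which has size $\nu$, is closed under $<\nu$-sequences, and contains the objects under discussion. Every stationary subset of $\nu^+\cap\Cof(\nu)$ contains $N\cap\nu^+$ for some $\nu$-model $N$.

\begin{lemma}\label{fusion}
Let $N$ be a $\nu$-model, let $q\in\qo\cap N$, and let $D_i\in N$ be dense open for $i<\nu$. Let $a:\nu\to N\cap\lambda$ be a bijection. There are a $\geq^*$-increasing sequence of conditions $q_i=(p_i,k_i)\in N$ with $q_0=q$, and a continuous increasing sequence of ordinals $\alpha_i<\nu$, such that, with $F_i=a[i]\times(Z\cap(\alpha_i+1))$:
\begin{enumerate}
\item $p^*=\bigcup_{i<\nu}p_i$ belongs to $\co$;
\item $(p_{i+1}\cup\sigma,k_{i+1})\in D_i$ for every $\sigma:F_i\to2$ compatible with $p^*$.
\end{enumerate}
\end{lemma}
\begin{proof}
We arrange that $p_j\uhr F_i=p_i\uhr F_i$ for all $j\geq i$. Start with $\alpha_0=0$. At a limit $i$, take an upper bound in $N$ whose first coordinate is $\bigcup_{j<i}p_j$.

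Given $q_i$ and $\alpha_i$, work in $N$. There are fewer than $\nu$ functions $\sigma:F_i\to2$ compatible with $p_i$, and we treat them one after another, building a $\geq^*$-increasing sequence above $q_i$. If $(p,k)$ is the current condition and $\sigma$ is the next function, choose $(p',k')\geq^*(p\cup\sigma,k)$ in $D_i$. Then pass to $(p'',k')$, where $p''$ agrees with $p_i$ on $F_i$ and with $p'$ elsewhere. Take unions of first coordinates at limits, and let $q_{i+1}$ be the final condition. This secures (2).

Once $p_j$ is defined, fix for each $\xi$ a club $C_{j,\xi}$ disjoint from the domain of the $\xi$-th column of $p_j$. Choose $\alpha_{i+1}>\alpha_i$ in all the clubs $C_{j,\xi}$ with $j\leq i+1$ and $\xi\in a[i+1]$.

If $i$ is a limit and $\xi\in a[i]$, then $\alpha_i\in C_{j,\xi}$ for all $j<i$. Hence $(\xi,\alpha_i)\notin\dom(p_i)$, and this pair never enters the domain later. Every column used by $p^*$ lies in $N$, so (1) follows.
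\end{proof}

\begin{remark}\label{completion}
Suppose in Lemma \ref{fusion} that every dense open set in $N$ contains some $D_i$. This can be arranged by shrinking the $D_i$. Suppose also that $\delta=N\cap\nu^+$ belongs to $T_w$, where $w$ is a subset of the $d$-part of $q$.

The heights of the $k_i$ then converge to $\delta$. For nonzero $z\in H(\nu^+)$, let $k^z$ be the union of the $k_i$, completed by $d(\delta)=z$ and $b_u(\delta)=0$. This is a condition in $\bo$, and $q^*=(p^*,k^1)$ is a $\geq^*$-extension of every $q_i$.

If a generic $h$ contains all the $q_i$, then Lemma \ref{determined} gives
\begin{equation}\label{read}
\big(p_{i+1}\cup(g\uhr F_i),\,k_{i+1}\big)\in h\cap D_i\cap N\qquad(i<\nu).
\end{equation}
In particular, $q^*$ is $N$-generic.
\end{remark}

For an injection $a:\nu\to\lambda$, define $g^a:\nu\times Z\to2$ by $g^a(i,\alpha)=g(a(i),\alpha)$.

\begin{corollary}\label{stage}
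Let $h\subseteq\qo$ be generic.
\begin{enumerate}
\item $V[h]$ has the same cofinalities as $V$. If $w\in H(\nu^+)^V$ and $w\subseteq d$, then $T_w$ is stationary in $V[h]$.
\item Let $\la D_i\mid i<\nu\ra\in V$ be a sequence of dense open sets. There are $(p,k)\in h$, an injection $a:\nu\to\lambda$ in $V$, and a club $C\subseteq\nu$ in $V$, with the following property. If $i\in C$ has uncountable cofinality and $\sigma:a[i]\times(Z\cap i)\to2$ is compatible with $p$, then $(p\cup\sigma,k)\in D_i$.
\item Let $f:\nu\to V$ belong to $V[h]$. There are in $V$ an injection $a:\nu\to\lambda$, a continuous increasing sequence $\la\alpha_i\mid i<\nu\ra$ below $\nu$, and a function $\Psi$ on $V_\nu$, such that for all $i<\nu$,
\[f(i)=\Psi\big(i,\,g^a\uhr(i\times(\alpha_i+1))\big).\]
In particular $f\in V[g^a]$, and the range of $f$ is covered by a set in $V$ of size $\nu$.
\end{enumerate}
\end{corollary}
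\begin{proof}
The $N$-genericity of $q^*$ shows that $\nu^+$ is preserved. It also shows that $q^*$ forces $\delta$ into every club with a name in $N$. Together with Lemma \ref{Q}(1) this gives (1). For (2), use the density of the conditions $q^*$, with $C=\{i\mid\alpha_i=i\}$. For (3), let $D_i$ consist of conditions deciding $f(i)$, and apply (\ref{read}).
\end{proof}

\subsection{The Certified Patterns}

A pattern $y\in V[h]$ of length $\nu^+$ is \emph{certified} if $y|\alpha\in V$ for all $\alpha<\nu^+$, and $d(\alpha)\neq y|\alpha$ for all sufficiently large limit ordinals $\alpha<\nu^+$.

\begin{proposition}\label{exact}
The certified patterns in $V[h]$ are exactly the patterns $\rho[\vec b]$ of the active edges $\rho$.
\end{proposition}
\begin{proof}
The pattern of an active edge is certified by the promises. Suppose that $q$ forces that $\dot y$ is certified, with bound $\beta$, and is not the pattern of an active edge. Choose a $\nu$-model $N\ni q,\dot y,\beta$ with $\delta=N\cap\nu^+\in T_\emptyset$, and use the notation of Remark \ref{completion}.

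For each $\alpha<\delta$, the conditions deciding $\dot y|\alpha$ are dense above $q$. By (\ref{read}), the value of $\dot y|\delta$ can therefore be read from $g$ alone. That is, there is a $\co$-name $\dot z$ such that $\dot y^h|\delta=\dot z^g$ for \emph{every} generic $h$ which contains all the $q_i$.

Take a generic $h\ni q^*$, and let $z=\dot y^h|\delta$. Then $z\in V$. Let $J=\bigcup_iJ^{k_i}\subseteq N$, and for $u\in J$ let $b_u^*=\bigcup_ib_u^{k_i}$. If $\rho$ is an active edge in $J$, then $\dot y^h$ and $\rho[\vec b]$ are distinct members of $N[h]$, so they differ below $N[h]\cap\nu^+=\delta$. Hence every edge $\rho$ in $J$ with $\rho[\vec b^*]=z$ contains an inactive switch. By $(*)$ there is a condition $p$ with $p^*\subseteq p\subseteq g$ which rejects all these switches and forces $\dot z=\check z$.

Now consider $(p,k^z)$. The only promises which $k^z$ can break concern edges containing a switch rejected by $p$. So $(p,k^z)\geq q_i$ for all $i$. This condition extends $q$ and forces $\dot y|\delta=z=d(\delta)$. Since $\delta>\beta$, this is a contradiction.
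\end{proof}

\section{The Main Theorem}\label{sec3}

The implication from (1) to (2) in Theorem \ref{main} follows from the three restrictions stated in the introduction. We now fix $\kappa,\lambda,\mu$ as in the theorem and an order $(S,<_S)$ satisfying (2). In subsection \ref{ground} we isolate the properties of the ground model which we use. Subsection \ref{poset} defines the forcing, and subsection \ref{measures} attaches a normal measure $W_s$ to each $s\in S$. In subsection \ref{order} we show that there are no other normal measures, and compute their order.

\subsection{The Ground Model}\label{ground}

Assume the $\GCH$.

\begin{definition}[$\lambda$-extenders]
A \emph{$\lambda$-extender} on $\kappa$ is a $(\kappa,\lambda)$-extender $F$ whose ultrapower $j_F:V\to M_F$ is well-founded and satisfies $H(\lambda)\subseteq M_F$ and $\lambda<j_F(\kappa)$.
\end{definition}

Every element of $M_F$ has the form $j_F(f)(\xi)$ with $\xi<\lambda$. Since $\cf(\lambda)>\kappa$, the model $M_F$ is closed under $\kappa$-sequences. Note also that $F$ and $H(\lambda)$ belong to $H(\lambda^+)$.

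\begin{lemma}\label{derived}
Suppose that $j:V\to M$ is a definable embedding with critical point $\kappa$ and $H(\lambda)\subseteq M$. Suppose that $j(f)(\kappa)=(\lambda,z)$, where $f:\kappa\to V_\kappa$ and $z\in H(\lambda^+)^M$. Let $F$ be the derived $(\kappa,\lambda)$-extender, and let $\pi:M_F\to M$ be the factor map. Then $F$ is a $\lambda$-extender, $\pi$ is the identity on $H(\lambda^+)^{M_F}$, and $j_F(f)(\kappa)=(\lambda,z)$.
\end{lemma}
\begin{proof}
The map $\pi$ is the identity below $\lambda$ and has $\lambda$ in its range, so $\pi(\lambda)=\lambda$. Hence it fixes all subsets of $\lambda$ in $M_F$, and with them all of $H(\lambda^+)^{M_F}$. Both $z$ and $H(\lambda)$ are in the range of $\pi$ and belong to $H(\lambda^+)^M$, so they are their own preimages. Finally, $\lambda<j(\kappa)$ gives $\lambda<j_F(\kappa)$.
\end{proof}

The construction uses only the following three properties of $V$.
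\begin{itemize}
\item[(A1)] The $\GCH$ holds.
\item[(A2)] There is a sequence $\vec T$ which assigns to each inaccessible $\nu\leq\kappa$ a family $\vec T^\nu=\la T^\nu_w\mid w\in H(\nu^+)\ra$ of pairwise disjoint stationary subsets of $\nu^+\cap\Cof(\nu)$. For every normal measure $U$ on $\kappa$, the $\kappa$-th entry of $j_U(\vec T)$ is $\vec T^\kappa$.
\item[(A3)] There is $\ell:\kappa\to V_\kappa$ such that for every $z\in H(\lambda^+)$ there is exactly one $\lambda$-extender $F$ with $j_F(\ell)(\kappa)=(\lambda,z)$.
\end{itemize}
The last clause of (A2) extends to every definable $j:V\to M$ with critical point $\kappa$. Indeed, the factor map from the derived normal ultrapower fixes all subsets of $H(\kappa^+)$.

\begin{lemma}
If $V=L[E]$ is an iterable extender model and $\kappa$ is strong, then (A1)--(A3) hold.
\end{lemma}
\begin{proof}
For extender models, and for the $\GCH$ in them, see \cite{St}. We use the following theorem of Steel and Schlutzenberg \cite{Sch}. \emph{Suppose that, in an iterable short extender mouse, $F$ is a total countably complete short extender whose support is a cardinal $\theta$, and $H(\theta)$ is contained in the ultrapower by $F$. Then the trivial completion of $F$ is on the extender sequence.}

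This applies to the normal measures on $\kappa$ and to the $\lambda$-extenders. (If $\lambda>\kappa^+$, the generators of a $\lambda$-extender $F$ are cofinal in $\lambda$, since otherwise $F\in M_F$.) By coherence, $M_U$ and $V$ have the same initial segment of height $\kappa^+$ for every normal measure $U$. Coherence also shows that the $\lambda$-extenders are well-ordered by the relation $F'\in M_F$.

For (A2), we use the canonical $\Diamond_{\nu^+}(\Cof(\nu))$-sequence $\la D_\alpha\ra$ of $L[E]$, as in \cite{FM} and \cite{B2}. It is uniformly definable over the initial segment of height $\nu^+$, and so is the canonical enumeration $\la w_i\mid i<\nu^+\ra$ of $H(\nu^+)$. Put $T^\nu_{w_i}=\{\alpha\in\nu^+\cap\Cof(\nu)\mid D_\alpha=\{i\}\}$.

For (A3), we start from a Laver function for the strong cardinal $\kappa$ \cite{GS}. This is a function $\ell_0:\kappa\to V_\kappa$ such that for every set $y$ and all large $\theta$, some $\theta$-strong embedding $j$ with critical point $\kappa$ satisfies $j(\ell_0)(\kappa)=y$. By Lemma \ref{derived}, for each $z\in H(\lambda^+)$ the set $\mathcal E_z$ of $\lambda$-extenders $F$ with $j_F(\ell_0)(\kappa)=(\lambda,z)$ is nonempty.

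Let $\ell(\nu)=\ell_0(\nu)$ if $\ell_0(\nu)$ is a pair $(\lambda',z')$ and no $\lambda'$-extender $F$ on $\nu$ satisfies $j_F(\ell_0\uhr\nu)(\nu)=(\lambda',z')$. Otherwise let $\ell(\nu)=\emptyset$. If $F\in\mathcal E_z$, then $M_F$ contains $H(\lambda)$ and is closed under $\kappa$-sequences, so it is correct about membership in $\mathcal E_z$. Thus $j_F(\ell)(\kappa)=(\lambda,z)$ if and only if $F\in\mathcal E_z$ and $\mathcal E_z\cap M_F=\emptyset$. The least member of $\mathcal E_z$ is the only such $F$.
\end{proof}

\subsection{The Algebra $\Salg$ and the Poset $\po$}\label{poset}

\begin{definition}[rooted algebras, $\Salg$, $\A_s$, $\iota_s$, $F_s$]
A $\lambda$-algebra $(A,e,x)$ is \emph{rooted} if $0\in A\subseteq\lambda$ and each $r\in A$ is the least $\xi$ with $e(0,\xi)=r$. We call the point $0$ its \emph{root}.

We define a $\lambda$-algebra $\Salg=(S,e,x)$. For $s\in S$, let $e(s,\cdot)$ be a surjection of $\lambda$ onto $S_{\leq s}=\{t\mid t\leq_Ss\}$ with $e(s,0)=s$. Let $A_s$ be the set of $\xi$ such that $e(s,\xi)\neq e(s,\zeta)$ for all $\zeta<\xi$. Then $\iota_s=e(s,\cdot)\uhr A_s$ is a bijection of $A_s$ onto $S_{\leq s}$. The remaining objects are defined by recursion on $<_S$.
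\begin{enumerate}
\item $x(s,\cdot)$ is the characteristic function of a subset of $\lambda$ which codes $H(\lambda)$ and the set $\{F_t\mid t<_Ss\}$.
\item $\A_s$ is the rooted algebra on $A_s$ for which $\iota_s$ is an embedding into $\Salg$.
\item $F_s$ is the unique $\lambda$-extender with $j_{F_s}(\ell)(\kappa)=(\lambda,\A_s)$. We write $M_s$ for $M_{F_s}$.
\end{enumerate}
\end{definition}

Thus every inner model containing $\A_s$ contains $H(\lambda)$ and the extenders $F_t$ for $t<_Ss$. Distinct elements of $S$ may well have the same algebra and the same extender.

\begin{lemma}\label{rigid}
Suppose that $\varphi$ embeds a rooted $\lambda$-algebra $\A'=(A',e',x')$ into $\Salg$ and maps its root to $s$. Then $\A'=\A_s$ and $\varphi=\iota_s$.
\end{lemma}
\begin{proof}
We have $\varphi(e'(0,\xi))=e(s,\xi)$. Since $\varphi$ is injective, $e'(0,\zeta)=e'(0,\xi)$ if and only if $e(s,\zeta)=e(s,\xi)$. So $A'=A_s$. For $r\in A'$ we get $\varphi(r)=\varphi(e'(0,r))=e(s,r)=\iota_s(r)$, and this determines $e'$ and $x'$.
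\end{proof}

\begin{definition}[stages, $\po$]
An inaccessible $\nu<\kappa$ is a \emph{stage} if $\ell[\nu]\subseteq V_\nu$ and $\ell(\nu)=(\lambda_\nu,\A^\nu)$, where $\lambda_\nu>\nu$ is a cardinal and $\A^\nu$ is a rooted $\lambda_\nu$-algebra.

The poset $\po=\po_{\kappa+1}$ is the iteration $\la\po_\nu,\dot\qo_\nu\mid\nu\leq\kappa\ra$ with nonstationary support. That is, the support of a condition is nonstationary in every inaccessible cardinal. The nontrivial iterands are as follows.
\begin{enumerate}
\item $\qo_0$ adds a Cohen real.
\item If $\nu$ is a stage, then $\qo_\nu=\qo(\A^\nu)$, defined at $\nu$ with $\lambda_\nu$ columns.
\item $\qo_\kappa=\qo(\Salg,\mu)$, defined at $\kappa$ with $\lambda$ columns.
\end{enumerate}
In (2) and (3) the poset is defined in $V[G_\nu]$, where $G_\nu\subseteq\po_\nu$ is generic, from the sets
\[T_w=\bigcup\{T^\nu_{\dot w}\mid\dot w\in H(\nu^+)^V\text{ is a $\po_\nu$-name and }\dot w^{G_\nu}=w\}.\]
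\end{definition}

Corollary \ref{iteration} will show, by induction on $\nu$, that the assumptions of Section \ref{sec2} hold in $V[G_\nu]$. Since $\kappa$ is a stage in each $M_s$, the stages are unbounded in $\kappa$. Let $\alpha^*$ be the least stage above $\alpha$. With the usual choice of names, $\po_{\alpha+1}\in V_{\alpha^*}$, and the iteration above $\alpha$ is forced to be $<\alpha^*$-closed. The next lemma is the fusion argument of \cite{FM}; see also \cite{B2}.

\begin{lemma}\label{nsfusion}
Let $\gamma\leq\kappa$ be an inaccessible limit of stages, and let $p\in\po_\gamma$.
\begin{enumerate}
\item For $\alpha<\gamma$, let $\mathcal D_\alpha$ be a family of fewer than $\alpha^*$ dense open subsets of $\po_\gamma$. There are $q\geq p$ and a club $C\subseteq\gamma$ such that for all $\alpha\in C$ and $D\in\mathcal D_\alpha$, the set
\[\{r\in\po_{\alpha+1}\mid r\fr(q\setminus(\alpha+1))\in D\}\]
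is dense above $q\uhr(\alpha+1)$.
\item For every $\gamma$-model $N\ni p$, the condition $p$ has an $N$-generic extension.
\end{enumerate}
\end{lemma}
\begin{proof}
We construct increasing conditions $p_i$ with $p_0=p$, and a continuous increasing sequence $\la\nu_i\mid i<\gamma\ra$. They will satisfy $\nu_i\notin\supp(p_i)$ and $p_j\uhr(\nu_i+1)=p_i\uhr(\nu_i+1)$ for $j\geq i$. For each $j$ we fix a club $C_j$ disjoint from $\supp(p_j)$. For $i=0$ and for successor $i$, we choose $\nu_i$ in $\bigcap_{j\leq i}C_j$.

Given $p_i$ and $\nu_i$, go through all pairs $(r,D)$ with $r\geq p_i\uhr(\nu_i+1)$ and $D\in\mathcal D_{\nu_i}$. For each pair, strengthen the part above $\nu_i$, by mixing names, so that some extension of $r$ followed by this part lies in $D$. There are fewer than $\nu_i^*$ pairs, so closure yields $p_{i+1}$.

At a limit $i$, the ordinal $\nu_i$ lies in every $C_j$ with $j<i$. Let $p_i$ be the union of the fixed initial segments below $\nu_i$, trivial at $\nu_i$, and an upper bound above $\nu_i$. The support of $p_i$ misses $\{\nu_j\mid j\leq i\}$, so $p_i$ is a condition. Then $q=\bigcup_ip_i\uhr\nu_i$ and $C=\{\nu_i\mid i<\gamma\}$ satisfy (1).

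For (2), enumerate the dense open sets in $N$ in order type $\gamma$, and let $\mathcal D_\alpha$ consist of the first $\alpha$ of them. Carry out each step in $N$. The conditions $r\fr(p_{i+1}\setminus(\nu_i+1))$ belong to $N$, and those lying in a given $D\in\mathcal D_{\nu_i}$ are predense above $q$.
\end{proof}

\begin{corollary}\label{iteration}
Let $\nu$ be a stage or $\kappa$.
\begin{enumerate}
\item In $V[G_\nu]$, the cardinal $\nu$ is inaccessible, the $\GCH$ holds from $\nu$ on, and the stationary subsets of $\nu^+\cap\Cof(\nu)$ from $V$ remain stationary. Every element of $H(\nu^+)^{V[G_\nu]}$ has a name in $H(\nu^+)^V$.
\item If $M\subseteq V$ is an inner model closed under $\nu$-sequences, then $M[G_\nu]$ is closed under $\nu$-sequences in $V[G_\nu]$.
\item $\po$ preserves cofinalities, and forces $2^\kappa=\lambda$ and $2^\lambda=\mu$.
\end{enumerate}
\end{corollary}
\begin{proof}
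If the stages below $\nu$ are bounded, then $\po_\nu$ is small and (1) and (2) are clear. Otherwise, $\nu$ remains inaccessible because the initial segments of $\po_\nu$ are small and the tails are closed. We have $\po_\nu\subseteq H(\nu^+)$. Below an $N$-generic condition, a name in $N$ for an element of $H(\nu^+)$, or for a $\nu$-sequence of ordinals, can be replaced by a name of size $\nu$. Thus Lemma \ref{nsfusion}(2) gives (1) and (2).

We show by induction that each $\po_\alpha$ preserves cofinalities. Successor steps follow from Corollary \ref{stage}(1). Let $\alpha$ be a limit of stages, so that $|\po_\alpha|\leq\alpha^+$. Suppose that a regular cardinal $\theta\leq\alpha^+$ acquires a cofinality $\rho<\theta$. If $\rho<\alpha$, the cofinal map is already added by $\po_{\rho+1}$, contrary to the induction hypothesis. Otherwise $\rho=\alpha$ is inaccessible and $\theta=\alpha^+$, contrary to Lemma \ref{nsfusion}(2).

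In $V[G_\kappa]$ we have $\lambda^\kappa=\lambda$ and $\mu^\lambda=\mu$. The columns and Corollary \ref{stage}(3) show that $\qo_\kappa$ forces $2^\kappa=\lambda$. The idle branches give $2^\lambda\geq\mu$. The reverse inequality holds because $\qo_\kappa$ is a $\kappa^{++}$-c.c.\ poset of size $\mu$.
\end{proof}

\subsection{The Measures $W_s$}\label{measures}

Let $G=G_\kappa*h\subseteq\po$ be generic, and put $V_1=V[G_\kappa]$. From now on $g$, $d$, $b_u$ and $T_w$ refer to the forcing at $\kappa$. By Lemma \ref{Q}(3), for $s\in S$ the embedding $\iota_s$ induces from $h$ a filter $h_s\subseteq\qo(\A_s)$ which is generic over $V_1$. It has the same $g$ and $d$ as $h$. Its branch at a point $r$ is $b_{\iota_s(r)}$, so its branch at the root is $b_s$.

Fix $s$ and let $j=j_{F_s}$. Then $j(\po)\uhr\kappa=\po_\kappa$, and $\kappa$ is a stage of $j(\po)$. By (A2) and Corollary \ref{iteration}(2), the iterand at $\kappa$ in $M_s[G_\kappa]$ is the poset $\qo(\A_s)$ of $V_1$. So $G_\kappa*h_s$ is generic for $j(\po)\uhr(\kappa+1)$ over $M_s$. For $p\in G_\kappa$ the condition $j(p)$ is trivial at $\kappa$, and hence $j(p)\uhr(\kappa+1)\in G_\kappa*h_s$.

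\begin{definition}[$H_s$]
Let $H_s$ be the filter on $j(\po_\kappa)$ generated by the conditions $r\fr(j(p)\setminus(\kappa+1))$, where $p\in G_\kappa$, $r\in G_\kappa*h_s$, and $r\geq j(p)\uhr(\kappa+1)$.
\end{definition}

\begin{lemma}\label{lift}
$H_s$ is generic over $M_s$. In $V[G]$, the embedding $j$ extends to an embedding $j_s:V[G]\to N_s$ with $j_s(G_\kappa)=H_s$, and $j_s$ is the ultrapower by a normal measure $W_s$ on $\kappa$.
\end{lemma}
\begin{proof}
A dense open subset of $j(\po_\kappa)$ in $M_s$ has the form $D=j(f)(\xi)$, where $\xi<\lambda$ and the values of $f$ are dense open subsets of $\po_\kappa$. Apply Lemma \ref{nsfusion}(1), with $\mathcal D_\nu=\{f(\zeta)\mid\zeta<\lambda_\nu\}$ for stages $\nu$, to obtain $q\in G_\kappa$ and a club $C$. Since $\kappa\in j(C)$, some $r\in G_\kappa*h_s$ above $j(q)\uhr(\kappa+1)$ satisfies $r\fr(j(q)\setminus(\kappa+1))\in D$. Thus $H_s$ is generic, and $j$ extends to $j:V_1\to M_s[H_s]$.

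For an injection $a:\kappa\to\lambda$ in $V_1$, define $\sigma_a:j(a)[\kappa]\times Z\to2$ by $\sigma_a(j(a)(i),\alpha)=g^a(i,\alpha)$. Here $Z=\kappa\cap\Cof(\omega)$. Since $g$ and $a$ belong to $M_s[H_s]$, so does $\sigma_a$. It is a condition in $j(\co)$, compatible with $j(p)$ for all conditions $p\subseteq g$. The conditions
\[(j(p)\cup\sigma_a,\ j(k)),\qquad(p,k)\in h,\]
form a directed subset of $j(\qo_\kappa)$, as $(p,k)$ and $a$ vary. We claim that it generates a generic filter.

Let $D=j(f)(\xi)$ be dense open, where $\xi<\lambda$ and the values of $f\in V_1$ are dense open in $\qo_\kappa$. For a stage $\nu$ put $D_\nu=\bigcap_{\zeta<\lambda_\nu}f(\zeta)$, and for other $\nu$ put $D_\nu=\qo_\kappa$. These sets are dense by closure. Let $(p,k)\in h$, $a$ and $C$ be given by Corollary \ref{stage}(2). The ordinal $\kappa$ belongs to $j(C)$ and has uncountable cofinality. By elementarity, $(j(p)\cup\sigma_a,j(k))\in D$, which proves the claim. We obtain $j_s:V[G]\to N_s$.

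Let $W_s=\{X\subseteq\kappa\mid\kappa\in j_s(X)\}$. For $\xi<\lambda$ and a stage $\nu$, let $\psi_\xi(\nu)$ be the index of $g_\xi\uhr\nu$ among the columns added at $\nu$, if it occurs there, and $0$ otherwise. The columns of $h_s$ are the $g_\zeta$, and $j_s(g_\xi)\uhr\kappa=g_\xi$. Hence $j_s(\psi_\xi)(\kappa)=\xi$. It follows that every element of $N_s$ has the form $j_s(f)(\kappa)$, so $j_s$ is the ultrapower by $W_s$.
\end{proof}

The measure $W_s$ determines $h_s$, and hence $b_s$. So the measures $W_s$ are pairwise distinct.

For an injection $a:\kappa\to\lambda$ in $V_1$ and a set $\Phi\in H(\kappa^+)^{V_1}$, let
\[X_{a,\Phi}=\{\nu<\kappa\mid g^a\uhr(\nu\times\nu)\in\Phi\}.\]

\begin{lemma}\label{base}
Let $W$ be any normal measure on $\kappa$ in $V[G]$. Then $W$ is generated by the sets $X_{a,\Phi}$ for which $g^a\in j_W(\Phi)$.
\end{lemma}
\begin{proof}
Since $j_W(g^a)\uhr(\kappa\times\kappa)=g^a$, we have $X_{a,\Phi}\in W$ if and only if $g^a\in j_W(\Phi)$. Given $X\in W$, apply Corollary \ref{stage}(3) to its characteristic function. Let $Y$ be the set of $\nu$ of uncountable cofinality with $\alpha_\nu=\nu$. Let $\Phi$ consist of the functions $\tau:\nu\times(Z\cap\nu)\to2$ in $V_1$ such that $\nu\in Y$ and $\Psi(\nu,\tau)=1$. Then $X_{a,\Phi}=X\cap Y\in W$.
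\end{proof}

\subsection{The Mitchell Order in $V[G]$}\label{order}

We use the following case of Hamkins' gap forcing theorem \cite{H}. \emph{Suppose that $G$ is generic for Cohen forcing followed by a $<\omega_2$-closed poset, and $j_W:V[G]\to N$ is the ultrapower by a normal measure of $V[G]$. Then $N=M[j_W(G)]$ for an inner model $M\subseteq V$, and $j_W\uhr V:V\to M$ is definable in $V$.}

\begin{proposition}\label{classification}
Every normal measure $W$ on $\kappa$ in $V[G]$ is $W_s$ for some $s\in S$.
\end{proposition}
\begin{proof}
Let $j_W:V[G]\to N=M[j_W(G)]$ and $j=j_W\uhr V$. We have $j_W(G)\uhr\kappa=G_\kappa$ and $M[G_\kappa]\subseteq V_1$. By Corollary \ref{iteration}(1), the models $M[G_\kappa]$ and $V_1$ have the same $H(\kappa^+)$.

Every $g_\xi$ belongs to $N$, none belongs to $V_1$, and the part of $j(\po)$ above $\kappa$ adds no subsets of $\kappa$. So $\kappa$ is a stage of $j(\po)$. Let $j(\ell)(\kappa)=(\lambda',\A')$, and let $h'$ be the generic which $j_W(G)$ provides at $\kappa$. Denote its generic objects by $g'$, $d'$ and $b'_v$. The results of Section \ref{sec2} apply to $h'$ over $M[G_\kappa]$. By (A2), the sets $T_w$ used there are the same as in $V_1$.

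\begin{claim}
$d'=d$.
\end{claim}
Let $w$ be a proper initial segment of $d$. By Corollary \ref{stage}(1), $T_w$ is stationary in $V[G]$, so it meets the club $c(d')$. Hence $w\subseteq d'$. This proves the claim.

\medskip
Let $\rho'$ be an edge of the diagram of $\A'$ which is active for $g'$. The initial segments of $\rho'[\vec b']$ lie in $M[G_\kappa]\subseteq V_1$, and $d'=d$. So this pattern is certified in $V_1[h]$. By Proposition \ref{exact}, it is the pattern of an active edge of the diagram of $(\Salg,\mu)$.

Every active vertex of the diagram of $\A'$ lies on an active edge, and on both sides distinct active vertices have distinct branches. We therefore obtain an injection $\varphi$ between the sets of active vertices such that $b'_v=b_{\varphi(v)}$. It takes active edges to active edges with the same labels. The edges (E1) show that $\varphi\uhr\lambda'$ is an increasing map into $\lambda$. The edges (E2) show that
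\[g'_\zeta=g_{\varphi(\zeta)}\quad\text{and}\quad\varphi(\zeta,\alpha,\epsilon)=(\varphi(\zeta),\alpha,\epsilon)\]
for all columns $\zeta$ and all active switches $(\zeta,\alpha,\epsilon)$.

\begin{claim}
$\lambda'=\lambda$, and $\varphi$ is the identity on columns.
\end{claim}
It suffices to show that each $\xi<\lambda$ is in $\varphi[\lambda']$. Since $g_\xi\in M[G_\kappa][h']$, Corollary \ref{stage}(3) gives an injection $a:\kappa\to\lambda'$ in $M[G_\kappa]$ with $g_\xi\in M[G_\kappa][(g')^a]$.

We check that $\varphi\circ a\in V_1$. Cover its range by a set $B\subseteq\lambda$ of size $\kappa$ in $V_1$. Some condition in $h$, say of height $\eta$, contains all columns of $B$ and gives them pairwise distinct branches. Thus $\la b_\zeta\uhr(\eta+1)\mid\zeta\in B\ra$ is an injective sequence in $V_1$. Some condition in $h'$ of height at least $\eta$ contains all the columns $a(i)$. Thus $\la b'_{a(i)}\uhr(\eta+1)\mid i<\kappa\ra\in M[G_\kappa]\subseteq V_1$. Comparing the two sequences gives $\varphi\circ a$.

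It follows that $(g')^a=g^{\varphi\circ a}$ and $g_\xi\in V_1[g^{\varphi\circ a}]$. By the mutual genericity of the columns, $\xi$ is in the range of $\varphi\circ a$. This proves the claim.

\medskip
The edges (E3) now show that the restriction of $\varphi$ to the points embeds $\A'$ into $\Salg$. By Lemma \ref{rigid}, there is $s\in S$ such that $\A'=\A_s$ and this restriction is $\iota_s$. So $h'$ and $h_s$ have the same generic objects.

Since $\A_s\in M$, we have $H(\lambda)\subseteq M$. Let $F\in V$ be the $(\kappa,\lambda)$-extender derived from $j$, with factor map $\pi$. By Lemma \ref{derived}, $F$ is a $\lambda$-extender and $j_F(\ell)(\kappa)=(\lambda,\A_s)$. Therefore $F=F_s$.

The map $\pi$ is the identity on $H(\lambda^+)^{M_s}$, so it extends to $\pi:M_s[G_\kappa]\to M[G_\kappa]$. This extension fixes every condition of $\qo(\A_s)$, and $h_s\subseteq h'$ by Lemma \ref{determined}. Also, $\pi(j_F(p))=j(p)\in j_W(G_\kappa)$ for all $p\in G_\kappa$. Hence $\pi$ maps the generators of $H_s$ into $j_W(G_\kappa)$. It therefore extends to
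\[\pi:M_s[H_s]\to M[j_W(G_\kappa)],\qquad\text{with }\ \pi\circ j_s\uhr V_1=j_W\uhr V_1.\]
Each $g^a$ is fixed by $\pi$. So $g^a\in j_s(\Phi)$ if and only if $g^a\in j_W(\Phi)$, and Lemma \ref{base} gives $W=W_s$.
\end{proof}

\begin{proposition}\label{mitchell}
For $s,t\in S$, we have $W_t\mo W_s$ if and only if $t<_Ss$.
\end{proposition}
\begin{proof}
Suppose that $t<_Ss$. Then $F_t\in M_s$. As $M_s$ is closed under $\kappa$-sequences, $j_{F_t}\uhr M_s$ is definable in $M_s$. The algebra $\A_t$ and the embedding $\iota_s^{-1}\circ\iota_t$ can be computed from $\A_s$ and the point $\iota_s^{-1}(t)$. So $h_t$ can be computed from $h_s$, and $h_t\in N_s$.

It follows that $H_t\in N_s$. By evaluating names in $H(\kappa^+)^V$, the model $N_s$ computes $j_t\uhr H(\kappa^+)^{V_1}$. It also contains $g$, all subsets of $\kappa$ in $V[G]$, and the set of injections from $\kappa$ to $\lambda$ in $V_1$, which is the same as in $M_s[G_\kappa]$. By Lemma \ref{base}, $W_t\in N_s$.

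Conversely, suppose that $W_t\in N_s$. The sequence of the generics at the stages below $\kappa$ belongs to $H(\kappa^+)^{V[G]}$, so $N_s$ computes its image under $j_t$. The $\kappa$-th entry of this image is $h_t$. Hence $b_t\in N_s$. The part of $j_{F_s}(\po)$ above $\kappa$ adds no $\kappa^+$-sequences, so $b_t\in M_s[G_\kappa][h_s]\subseteq V_1[h_s]$.

Consider the edge (E3) of the point $t$ and the column $0$. Its pattern is $\la x(t,0),b_t,b_0,b_t\ra$, where $b_0$ is the branch of that column. This pattern belongs to $V_1[h_s]$ and is certified. We apply Proposition \ref{exact} to $\qo(\A_s)$ over $V_1$, and find that $b_t$ is the branch of a point of $\A_s$. Thus $b_t=b_r$ for some $r\leq_Ss$, and so $t\leq_Ss$. Finally $t\neq s$, since no normal measure belongs to its own ultrapower.
\end{proof}

By Propositions \ref{classification} and \ref{mitchell}, the map $s\mapsto W_s$ is an isomorphism of $(S,<_S)$ with $\mo(\kappa)^{V[G]}$. Together with Corollary \ref{iteration}(3), this completes the proof of Theorem \ref{main}. \qed

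\subsection{Applications}

Let $V$ and $\kappa$ be as in Theorem \ref{main}. All the extensions below preserve cofinalities.

\medskip
\noindent\textbf{First application -- all orders at one cardinal.} Every nonempty well-founded order is isomorphic to $\mo(\kappa)$ in some generic extension. Take a regular $\lambda>\kappa$ with $\lambda\geq|S|$, and let $\mu=\lambda^+$.

\medskip
\noindent\textbf{Second application -- the number of normal measures.} Let $\cf(\lambda)>\kappa$, and let $\tau$ be any nonzero cardinal. There is an extension in which $2^\kappa=\lambda$ and $\kappa$ carries exactly $\tau$ normal measures. Take an antichain of size $\tau$, and let $\mu=\max(\lambda,\tau)^+$. For example, $\kappa$ can carry a unique normal measure while $2^\kappa=\kappa^{+\kappa^+}$ is singular.

\medskip
\noindent\textbf{Third application -- linear orders.} Let $\cf(\lambda)>\kappa$ and $0<\rho\leq\lambda^+$. There is an extension in which $2^\kappa=\lambda$ and $\mo(\kappa)$ is a well-order of type $\rho$. So the linearity of $\mo(\kappa)$ puts no upper bound on $2^\kappa$, even when $o(\kappa)$ takes its largest possible value $(2^\kappa)^+$.

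\section{Open Questions}\label{sec4}

\noindent\textbf{Question 1.} The extender model was used only to obtain (A1)--(A3). Does Theorem \ref{main} hold over every model of the $\GCH$ in which $\kappa$ is strong?

\medskip
\noindent\textbf{Question 2.} Which orders can be $\mo(\kappa)$ when $\kappa$ is supercompact and $2^\kappa>\kappa^+$?

\medskip
\noindent\textbf{Question 3.} We have classified only the normal measures. Can the construction be combined with that of \cite{BK} to give a model of the Ultrapower Axiom with a measurable cardinal $\kappa$ such that $2^\kappa>\kappa^{++}$?

\end{document}
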